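\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{maincor}[theorem]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{claim}[thm]{Claim}

\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\ba}{\boldsymbol{\alpha}}
\newcommand{\bb}{\boldsymbol{\beta}}
\newcommand{\bg}{\boldsymbol{\gamma}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\En}{\mathcal{E}}

\title[Virtual actions of mapping class groups]{Virtual actions of mapping class groups on negatively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that when $g$ is large, no finite index subgroup of the mapping class group of a closed genus $g$ surface has a non-elementary isometric action on a complete simply connected manifold of sectional curvature at most $-1$. Nothing is assumed about the dimension, the pinching, the Hermitian sectional curvature, or the discreteness of the action. In particular, every homomorphism from such a subgroup to the fundamental group of a closed negatively curved manifold has cyclic image. In non-positive curvature, we show that if an action has no fixed point, then there are linearly many disjoint subsurfaces, each of which acts without a fixed point.
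\end{abstract}

\maketitle

\section{Introduction}
Let $\Sigma_g$ be a closed oriented surface of genus $g$, let $\Mod_g$ be its mapping class group, and let $\Gamma\leq\Mod_g$ have finite index. For cocompact higher rank lattices, the geometric superrigidity theorem of Mok--Siu--Yeung \cite{MSY} excludes interesting actions on negatively curved manifolds. It is natural to ask if the same holds for $\Gamma$. It does not when $g\leq 2$, as $\Gamma$ can then surject onto a non-abelian free group \cite{Korkmaz}. In every genus $g\geq2$, the group $\Gamma$ has a non-elementary action on a Gromov hyperbolic space, the curve complex, so coarse geometry alone cannot answer the question.

Harmonic maps give information under a stronger curvature condition. Building on work of Markovi\'c \cite{Markovic}, To\v{s}i\'c \cite[Theorem 4]{Tosic} studied homomorphisms from finite index subgroups of punctured mapping class groups of genus $g\geq3$ to $\pi_1(M)$, for $M$ convex cocompact with negative \emph{Hermitian} sectional curvature. He showed that those which are non-cyclic on the point-pushing subgroup virtually factor through surface groups. This leaves open whether non-cyclic homomorphisms exist, and the method relies on a Bochner formula that is not available for general negatively curved targets.

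We answer the question for closed surfaces of large genus. A \emph{Hadamard manifold} is a complete simply connected Riemannian manifold of non-positive sectional curvature. When the curvature is at most $-1$, an isometric action is \emph{elementary} if its limit set has at most two points.

\begin{theorem}\label{thm:negative}
There exists $g_0$ with the following property. Let $g\geq g_0$, let $\Gamma\leq\Mod_g$ be a finite index subgroup, and let $X$ be a Hadamard manifold of sectional curvature at most $-1$. Then every isometric action of $\Gamma$ on $X$ is elementary.
\end{theorem}

The constant $g_0$ depends neither on $\Gamma$ nor on $X$. In non-positive curvature there are many actions without a fixed point, such as the action on Siegel space, in which $g$ disjoint handles all act without a fixed point. Our second theorem says that this feature is unavoidable.

\begin{theorem}\label{thm:nonpositive}
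There exist $g_0$, $c>0$, and a compact connected surface $S_*$ of genus at least three with the following property. Let $g\geq g_0$, and let a finite index subgroup $\Gamma\leq\Mod_g$ act isometrically on a Hadamard manifold $X$ with no fixed point in $X$. Then $\Sigma_g$ contains at least $cg$ pairwise disjoint copies $S_i$ of $S_*$, each with connected complement, such that for every $i$ the subgroup of $\Gamma$ supported in $S_i$ has no fixed point in $X$.
\end{theorem}

\subsection{Negatively curved manifolds and rank one groups}
Following \cite{Tosic}, a homomorphism from a subgroup of the once-punctured mapping class group $\Mod_{g,1}$ is \emph{strongly point-pushing} if its restriction to the point-pushing subgroup has non-cyclic image. We count the trivial group as cyclic.

\begin{maincor}\label{cor:manifolds}
Let $g\geq g_0$, and let $M$ be a closed negatively curved manifold, or more generally a convex cocompact manifold whose sectional curvature has a negative upper bound.
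\begin{enumerate}
\item Every homomorphism from a finite index subgroup of $\Mod_g$ to $\pi_1(M)$ has cyclic image.
\item Every homomorphism from a finite index subgroup of $\Mod_{g,1}$ to $\pi_1(M)$ has cyclic image or is strongly point-pushing.
\item The image of any homomorphism from a finite index subgroup of $\Mod_g$ to $\mathrm{SO}(n,1)$, $\mathrm{SU}(n,1)$, $\mathrm{Sp}(n,1)$ or $F_4^{-20}$ has amenable closure.
\end{enumerate}
\end{maincor}

For the full group $\Mod_g$, Bridson \cite{Bridson} proved a fixed point theorem for semisimple actions on $\mathrm{CAT}(0)$ spaces of dimension less than $g$. Funar \cite{Funar} treated homomorphisms to torsion-free cocompact lattices in $\mathrm{SO}(n,1)$, and asked about general homomorphisms to $\mathrm{SO}(n,1)$. The closest statement for finite index subgroups comes from a recent preprint of Yang \cite{Yang}, which, as reported in \cite{CFS}, claims property (T) for $\Mod_g$ when $g\geq5$. That would give Theorem \ref{thm:negative} for real and complex hyperbolic spaces. It would not give the general case, since cocompact lattices in $\mathrm{Sp}(n,1)$, $n\geq2$, have property (T). We make no use of \cite{Yang}.

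\subsection{Hyperbolic quotients}
Behrstock--Hagen--Martin--Sisto \cite{BHMS} showed that $\Mod_g$ has non-elementary Gromov hyperbolic quotients, provided that certain auxiliary hyperbolic groups are residually finite. Theorem \ref{thm:nonpositive} shows that such quotients cannot come from manifolds.

\begin{maincor}\label{cor:hyperbolic}
For all sufficiently large $g$, every isometric action of a Gromov hyperbolic quotient of $\Mod_g$ on a Hadamard manifold has a fixed point.
\end{maincor}

We do not compute $g_0$. We also do not exclude infinite cyclic images, which are the subject of Ivanov's conjecture, or strongly point-pushing homomorphisms for punctured surfaces.

\subsection{Outline and organization}
The two theorems are proved together. In the setting of Theorem \ref{thm:negative}, call a subsurface \emph{active} if the subgroup of $\Gamma$ supported in it is non-elementary. Disjoint subsurfaces cannot both be active. Since the index of $\Gamma$ is arbitrary, this only says that the \emph{proportion} $a(n)$ of active subsurfaces, of a fixed genus and with $n$ boundary components, is small when $g$ is large. The main task is to show that it vanishes. We do so by showing that otherwise $a(n)$ would grow both subexponentially and exponentially in $n$.

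\smallskip
\textbf{Ingredient 1. Angles between stabilizers.} On a surface with many boundary components, consider two disjoint curves, each enclosing two of them. In \S\ref{sec:angles} we show that the fixed spaces of their stabilizers are almost orthogonal, modulo invariant vectors, in every orthogonal representation. The proof is a Hodge index argument on a complex surface inside a configuration space. It is in the spirit of Nori's weak Lefschetz theorem \cite{Nori}. Hodge theory was applied to finite quotients of curve complexes by Boggi, see \cite{Putman}.

\smallskip
\textbf{Ingredient 2. A fixed point theorem with exceptions.} Angle bounds lead to fixed points by Garland's method \cite{Garland}, as developed by Dymara--Januszkiewicz \cite{DJ} and, for curved targets, by Wang \cite{Wang} and Izeki--Nayatani \cite{IN}. In \S\ref{sec:fixed} we prove a version in which a small proportion of the vertex groups may act arbitrarily. The way we discard them is related to the treatment of heavy faces in \cite{KKL}. This gives subexponential growth.

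\smallskip
\textbf{Ingredient 3. Infinite genus.} As $g\to\infty$, the indicator functions of the sets of active subsurfaces converge to vectors in a representation of the infinite genus mapping class group. In \S\ref{sec:infinite} we obtain exponential growth by constructing exponentially many orthogonal vectors there. The tool is a de Finetti type lemma, analogous to results of Gohm--K\"ostler for braid groups \cite{GK} and proved by a classical comparison of norms \cite[Chapter 1]{Kallenberg}. A passage to infinite rank is also used in \cite{FSS} to prove property (T) for other groups.

\smallskip
In \S\ref{sec:reduction} we state two propositions and derive Theorems \ref{thm:negative} and \ref{thm:nonpositive} from them. The first is proved in \S\ref{sec:angles}--\S\ref{sec:fixed} and the second in \S\ref{sec:infinite}--\S\ref{sec:spread}. The corollaries are proved in \S\ref{sec:applications}.

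\section{Reduction to subsurfaces of bounded complexity}\label{sec:reduction}

\subsection{Notation}
We work in either of two settings.
\begin{enumerate}
\item[(E)] $X$ is a Hadamard manifold. A group acting isometrically on $X$ is \emph{small} if it fixes a point, or equivalently has bounded orbits.
\item[(N)] $X$ is a Hadamard manifold of curvature at most $-1$. A group acting isometrically on $X$ is \emph{small} if it is elementary.
\end{enumerate}
In setting (N) we use the following standard facts. The centralizer of a group fixes its limit set pointwise. A group fixing two points of $\partial X$ preserves a geodesic and is elementary, and a group fixing three is bounded. A group fixing $\xi\in\partial X$ has a Busemann homomorphism $\chi$ to $\mathbb{R}$, which is non-zero exactly on its loxodromic elements. If $\chi=0$, the limit set is contained in $\{\xi\}$.

\begin{lemma}\label{lm:small}
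\leavevmode
\begin{enumerate}
\item Smallness passes to subgroups and to finite index overgroups.
\item Two commuting small groups generate a small group.
\item In setting \textup{(N)}, at least one of any two commuting groups is small, and a small group has the same limit set as each of its unbounded subgroups.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) is clear. For (2), if $K_1$ fixes $x\in X$, then $K_2K_1x=K_2x$. It remains to consider two unbounded groups in setting (N). Both preserve the union of their limit sets. If this finite set has at least two points, then $K_1K_2$ virtually preserves a geodesic. If it is a single point, neither group contains a loxodromic element, so $\chi$ vanishes on $K_1K_2$. Part (3) follows from the facts above, and from the fact that an unbounded group of isometries of a line contains a non-trivial translation.
\end{proof}

We refer to the boundary components of a surface $Z$ as \emph{holes}, and write $\Mod(Z)$ for the group of compactly supported mapping classes fixing $\partial Z$ pointwise. A compact connected surface has \emph{type} $(h,n)$ if it has genus $h$ and $n\geq1$ holes. A compact connected subsurface is \emph{plain} if its complement is connected. Any orientation-preserving homeomorphism between two plain subsurfaces of $\Sigma_g$ extends to $\Sigma_g$.

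Put $G=\Mod_g$, and let $G(S)$ be the image of $\Mod(S)$ for a subsurface $S\subset\Sigma_g$. Fix a finite index subgroup $\Gamma\leq G$ acting isometrically on $X$.

\begin{definition}
A subsurface $S$ is \emph{active} if $\Gamma\cap G(S)$ is not small.
\end{definition}

If $G_1,\dots,G_k$ are commuting subgroups of $G$, then $\prod(\Gamma\cap G_i)$ has finite index in $\prod G_i$. By Lemma \ref{lm:small},
\begin{equation}\label{eq:product}
\text{if every }\Gamma\cap G_i\text{ is small, then so is }\Gamma\cap(G_1\cdots G_k).
\end{equation}

\subsection{The two main propositions}
Let $Z$ have type $(h,n)$, with $n\geq6$ and with parameterized holes, and let $A,B$ be disjoint sets of holes. Let $H=H(Z;A,B)$ be the group of mapping classes that respect the parameterizations, preserve each of the sets $A$ and $B$, and fix every other hole. It contains $\Mod(Z)$ with finite index.

\begin{definition}
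A \emph{merge} is the isotopy class of a curve in $Z$ that bounds a pair of pants together with one hole in $A$ and one hole in $B$. An \emph{$N$-merge} $\ba$ is an ordered collection of $N$ merges whose pairs of pants are disjoint. We write $Z_{\ba}$ for the surface of type $(h,n-N)$ obtained by removing these pants, and $H_{\ba}\leq H$ for the subgroup fixing each curve of $\ba$.
\end{definition}

The group $H$ is transitive on $N$-merges. The group $H_{\ba}\cap\Mod(Z)$ is generated by $\Mod(Z_{\ba})$ and the Dehn twists about the $2N$ holes enclosed by $\ba$, and these twists are central in it.

\begin{proposition}\label{prop:descent}
Let $\eta=10^{-9}$. For all $h\geq0$ and $N\geq1$ there exists $n_0(h,N)\geq20N$ such that the following holds in both settings. Let $Z$ have type $(h,n)$ with $n\geq n_0(h,N)$, let $|A|,|B|\geq n/10$, and let $\ba$ be an $N$-merge. Suppose that a finite index subgroup $\Lambda\leq\Mod(Z)$ acts isometrically on $X$ and is not small. Then for a proportion at least $\eta$ of the cosets $\Lambda x\in\Lambda\backslash H$, the group $\Lambda\cap H_{x\ba}$ is not small.
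\end{proposition}

\begin{proposition}\label{prop:spread}
For all $h\geq0$ and $b\geq n_0(h,1)$ there exists $c>0$ such that the following holds in both settings, for all $g$, $\Gamma$ and $X$. If some plain subsurface of type $(h,b)$ is active, then there are at least $cg$ pairwise disjoint active plain subsurfaces of type $(h,b)$.
\end{proposition}

In the rest of this section we derive the theorems from these propositions. Set
\begin{gather*}
b_0=n_0(0,1),\qquad h_0=2b_0,\qquad b_1=\max_{h\leq h_0}n_0(h,1),\\
h_*=2h_0+2b_1,\qquad b_*=n_0(h_*,1),
\end{gather*}
and let $S_*$ have type $(h_*,b_*)$. We assume that $g\geq h_*+b_*$ and that
\begin{equation}\label{eq:hyp}
\text{no plain subsurface of type }(h_*,b_*)\text{ is active},
\end{equation}
and we show that $\Gamma$ is small.

\subsection{Subsurfaces of bounded genus}
A plain subsurface of type $(h',b')$ with $h'+b'\leq h_*$ lies in a plain subsurface of type $(h_*,b_*)$, so it is inactive by (\ref{eq:hyp}). This applies in particular to non-separating annuli.

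\begin{lemma}\label{lm:bounded-genus}
Every compact connected subsurface of $\Sigma_g$ of genus $h\leq h_0$ is inactive.
\end{lemma}
\begin{proof}
Call a subsurface $S$ of type $(h,b)$ \emph{admissible} if $b\geq b_1$, every complementary component has at least two holes, at most one of these components is non-planar, and the non-planar one, if it exists, has at least $b/3$ holes. Every hole of such an $S$ is non-separating in $\Sigma_g$. We show by induction on $b$ that admissible subsurfaces are inactive.

Suppose that $b=b_1$. The union of $S$ with its planar complementary components has Euler characteristic at least $2-2h_0-2b_1=2-h_*$. It is therefore a proper subsurface. It is plain, of some type $(h',b')$ with $h'+b'\leq h_*$, so $S$ is inactive.

Suppose that $b>b_1$. We choose sets $A,B$ of holes as follows. If every complementary component has fewer than $b/3$ holes, then all of them are planar. We divide the components into two families, each with at least $b/3$ holes in total, and let $A,B$ be the corresponding sets of holes. Otherwise let $U$ be a component with $u\geq b/3$ holes, chosen to be the non-planar one if there is one. If $u\geq b/2$, we divide the holes of $U$ as evenly as possible into $A$ and $B$. If $u<b/2$, we let $A$ consist of the holes of $U$, and $B$ of all the other holes.

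In each case $|A|,|B|\geq b/10$, and $S_\alpha$ is admissible for every merge $\alpha$. Indeed, in the first case two different planar components are joined into a planar one. In the second, $U$ is replaced by a component with $u-1\geq(b-1)/3$ holes. In the third, $U$ is joined to a planar component, and the result has at least $u+1$ holes.

If $S$ were active, Proposition \ref{prop:descent} would apply with $N=1$ to the preimage $\Lambda$ of $\Gamma$ in $\Mod(S)$, and would give a merge $\alpha$ such that $\Lambda\cap H_\alpha$ is not small. This contradicts (\ref{eq:product}), because $S_\alpha$ and the annuli around the two enclosed holes are inactive. The induction is complete.

Now let $S$ be any compact connected subsurface of genus $h\leq h_0$. Choose a maximal family of disjoint curves outside $S$ whose union does not separate $\Sigma_g$, and let $S'$ be the complement of a neighbourhood of this family. By maximality, each component of $S'\setminus S$ is planar and is attached to $S$ along one circle. Thus $S'$ has genus $h$ and $2(g-h)\geq b_1$ holes, and its complement is a union of annuli. It is admissible and contains $S$.
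\end{proof}

\subsection{Proof of Theorems \ref{thm:negative} and \ref{thm:nonpositive}}
Let $\pi:\Sigma_g\to S^2$ be a simple branched cover of degree three, which has $2g+4$ branch points. We use the theorem of Hilden \cite{Hilden} (see also \cite[Theorem 4.1]{BE}) that every element of $\Mod_g$ is represented by the lift of a homeomorphism of $S^2$ preserving the branch set.

Consider subsurfaces $Q\subset S^2$ that contain no branch point, and whose complement consists of $b\geq b_0$ disks, each containing a branch point. Let $\Lambda_Q\leq\Mod(Q)$ consist of the classes that have a lift supported in $\pi^{-1}(Q)$ and lying in $\Gamma$. This is a finite index subgroup, and lifting is a homomorphism $\Lambda_Q\to\Gamma$. We claim that $\Lambda_Q$ is small.

If $b=b_0$, each component of $\pi^{-1}(Q)$ has Euler characteristic at least $3(2-b_0)$, and hence genus at most $h_0$. The claim follows from Lemma \ref{lm:bounded-genus} and (\ref{eq:product}). If $b>b_0$, divide the holes of $Q$ as evenly as possible into $A$ and $B$. For any merge $\alpha$, a finite index subgroup of $\Lambda_Q\cap H_\alpha$ is generated by $\Lambda_{Q_\alpha}$ and by powers of two central Dehn twists. Suitable powers of these lift to multitwists, which generate small groups because annuli are inactive. By induction and Lemma \ref{lm:small}, the group $\Lambda_Q\cap H_\alpha$ is small for every $\alpha$. Proposition \ref{prop:descent} then shows that $\Lambda_Q$ is small.

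Take $Q$ to be the complement of small disks around the branch points. By Hilden's theorem, the image of $\Lambda_Q$ has finite index in $\Gamma$. Thus (\ref{eq:hyp}) implies that $\Gamma$ is small.

Consequently, if $\Gamma$ is not small, then some plain copy of $S_*$ is active, and Proposition \ref{prop:spread} gives at least $cg$ disjoint active copies. In setting (E), this is Theorem \ref{thm:nonpositive}. In setting (N), it contradicts Lemma \ref{lm:small}(3) once $cg>1$, which proves Theorem \ref{thm:negative}. \qed

\section{Angles between curve stabilizers}\label{sec:angles}
All representations are orthogonal representations on real Hilbert spaces, possibly of infinite dimension. We write $E_{\ba}$ for the orthogonal projection onto the vectors fixed by $H_{\ba}$, with $H_\emptyset=H$. Juxtaposition denotes the union of disjoint collections of merges.

\begin{proposition}\label{prop:angles}
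Given $h$, $N$ and $\lambda>0$, the following holds for all sufficiently large $n$. Let $Z$ have type $(h,n)$, let $|A|,|B|\geq n/10$, and let $\bg\ba\bb$ be a $k$-merge with $k\leq4N$. Then in every representation of $H_{\bg}$,
\[
\norm{E_{\bg\ba}E_{\bg\bb}-E_{\bg}}\leq\lambda.
\]
\end{proposition}

This follows from the case of two curves.

\begin{lemma}\label{lm:two-curves}
Let $r=\min(|A|,|B|)\geq2$, and let $\alpha\beta$ be a $2$-merge. In every representation of $H$,
\[
\norm{E_\alpha E_\beta-E_\emptyset}\leq\frac{1}{r-1}+\frac{2h+3n}{(r-1)^2}.
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:angles}]
The Dehn twists about the holes of $Z$ and the curves of $\bg$ generate a normal subgroup of $H_{\bg}$, which lies in all the stabilizers under consideration. We may restrict to its fixed vectors. The quotient of $H_{\bg}$ by this subgroup is the quotient of $H(Z_{\bg};A',B')$ by its boundary twists, where $A',B'$ consist of the holes of $A,B$ not enclosed by $\bg$. Lemma \ref{lm:two-curves} therefore gives the bound $O(1/n)$ when $\ba$ and $\bb$ are single curves. Since $E_{\bg\ba\bb}E_{\bg\bb}=E_{\bg\bb}$, we have
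\[
\norm{E_{\bg\ba\ba'}E_{\bg\bb}-E_{\bg}}\leq\norm{E_{\bg\ba\ba'}E_{\bg\ba\bb}-E_{\bg\ba}}+\norm{E_{\bg\ba}E_{\bg\bb}-E_{\bg}}.
\]
By this inequality and its adjoint, the norm in the proposition is bounded by a sum of at most $16N^2$ terms of size $O(1/n)$.
\end{proof}

The rest of this section proves Lemma \ref{lm:two-curves}.

\subsection{Reduction to an inner product}
As above, we may assume that boundary twists act trivially. We then regard the holes as marked points $x_1,\dots,x_n$ on a closed Riemann surface $\mathcal{C}$ of genus $h$, and merges as arcs from $A$ to $B$. We may also assume that the representation $V$ has no non-zero $H$-invariant vectors.

Choose $\sigma\in H$ exchanging $\alpha$ and $\beta$. Since $\sigma^2\in H_\alpha$, the operator $E_\alpha\sigma E_\alpha$ is self-adjoint, and it has the same norm as $E_\alpha E_\beta$. It therefore suffices to bound $|\rho|$, where $\rho=\langle v,\sigma v\rangle$ and $v$ is a unit vector fixed by $H_\alpha$. Setting $v(x\alpha)=xv$ assigns a unit vector to each arc from $A$ to $B$. By transitivity on $2$-merges, the vectors of any two disjoint arcs have inner product $\rho$. Taking the norm of the sum over $r$ disjoint arcs gives
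\[
\rho\geq-1/(r-1).
\]

Let $\Pi\leq H$ be the image of the fundamental group of the ordered configuration space $\mathrm{Conf}_n(\mathcal{C})$. It is normal by the Birman exact sequence. We may thus treat separately the case where $\Pi$ acts trivially and the case $V^\Pi=0$.

Suppose that $\Pi$ acts trivially. As $\Pi$ is transitive on arcs with given endpoints, the vector of an arc depends only on its endpoints $(i,j)\in A\times B$, and we call it $v_{ij}$. The sum of all the $v_{ij}$ is invariant, so it is zero. Hence
\[
\sum_{i\neq k,\ j\neq l}\langle v_{ij},v_{kl}\rangle=|A||B|-\sum_i\Big\lVert\sum_jv_{ij}\Big\rVert^2-\sum_j\Big\lVert\sum_iv_{ij}\Big\rVert^2\leq|A||B|,
\]
so $\rho\leq(r-1)^{-2}$. From now on we assume that $V^\Pi=0$.

\subsection{A complex surface in configuration space}
Let $L_0$ be a very ample line bundle of degree $\ell$ on $\mathcal{C}$, and let $L=L_0^{\boxtimes n}$. Let $W_0\subset\mathcal{C}^n$ be the intersection of $n-2$ general members of $|L|$. It is a smooth connected surface, transverse to every intersection of the diagonals $\Delta_{ij}$. Put $W^\circ=W_0\cap\mathrm{Conf}_n(\mathcal{C})$. By the Lefschetz theorem for smooth quasiprojective varieties \cite[Part II, \S5.1]{GM}, the group $\pi_1(W^\circ)$ surjects onto $\pi_1(\mathrm{Conf}_n(\mathcal{C}))$. Thus $V$ defines a flat bundle $\mathcal{V}$ over $W^\circ$ with no non-zero parallel sections.

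Put $d=(n-2)!\,\ell^{n-2}$. On a diagonal where $k$ coordinates coincide, $L$ has degree $k\ell$ in the common coordinate. For distinct indices, $W_0$ therefore meets $\Delta_{ij}\cap\Delta_{kl}$ in $4d$ points and $\Delta_{ij}\cap\Delta_{jk}$ in $3d$ points. The normal bundle of $\Delta_{ij}$ is $T\mathcal{C}$, so the curve $W_0\cap\Delta_{ij}$ has self-intersection $(2-2h)d$.

Let $W$ be the blow-up of $W_0$ at all the points where three coordinates coincide, and let $D_{ij}$ be the strict transform of $W_0\cap\Delta_{ij}$. Then $W\setminus W^\circ$ has simple normal crossings, the curves $D_{ij}$ and $D_{jk}$ are disjoint, and
\begin{equation}\label{eq:intersections}
D_{ij}\cdot D_{kl}=4d,\qquad D_{ij}^2=-\big(2h-2+3(n-2)\big)d.
\end{equation}

Fix a metric on $\mathcal{C}$. As a configuration approaches $D_{ij}$ in $W$, the ratio $\mathrm{dist}(x_i,x_j)/\mathrm{dist}(x_i,x_k)$ tends to zero for every $k\neq i,j$. For $(i,j)\in A\times B$, the short geodesic from $x_i$ to $x_j$ is thus a continuously varying arc that avoids the other points, over $U_{ij}\cap W^\circ$ for a small neighbourhood $U_{ij}$ of $D_{ij}$. It defines a parallel unit section $v_{ij}$ of $\mathcal{V}$ there. Shrink the neighbourhoods so that two different ones $U_{ij},U_{kl}$ meet only if the four indices are distinct, and so that the two arcs are then disjoint. On the overlap we have $\langle v_{ij},v_{kl}\rangle=\rho$.

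Choose a Hermitian metric on $\mathcal{O}(D_{ij})$ for which the canonical section has norm one outside a compact subset of $U_{ij}$. Its Chern form $\theta_{ij}$ is supported in $U_{ij}$. Hence
\[
\theta=\sum_{(i,j)\in A\times B}\theta_{ij}\otimes v_{ij}
\]
is a closed real $(1,1)$-form on $W^\circ$ with values in $\mathcal{V}$. By (\ref{eq:intersections}),
\begin{equation}\label{eq:square}
\int_{W^\circ}\langle\theta\wedge\theta\rangle=|A||B|\,d\,\Big(4(|A|-1)(|B|-1)\rho-(2h+3n-8)\Big).
\end{equation}

\subsection{The Hodge index inequality}
The required upper bound on $\rho$ follows from (\ref{eq:square}) and the next claim.

\begin{claim}
We have $\int_{W^\circ}\langle\theta\wedge\theta\rangle\leq0$.
\end{claim}
\begin{proof}
Give $W^\circ$ a K\"ahler metric $\omega$ of Poincar\'e type. It is complete, has finite volume, and dominates a smooth metric on $W$. Then $\theta$ is bounded, so $\mathrm{tr}_\omega\theta\in L^2(\mathcal{V})$.

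The image of $C_c^\infty(\mathcal{V})$ under the Laplacian $\mathrm{tr}_\omega dd^c$ is dense in $L^2(\mathcal{V})$. Indeed, an $L^2$ section $s$ orthogonal to this image is smooth and harmonic. It satisfies $\int\varphi^2|\nabla s|^2\leq4\int|d\varphi|^2|s|^2$ for every compactly supported cutoff $\varphi$. By completeness $s$ is parallel, so it is zero.

Choose $u_k\in C_c^\infty(\mathcal{V})$ such that the forms $\theta_k=\theta-dd^cu_k$ satisfy $\mathrm{tr}_\omega\theta_k\to0$ in $L^2$. On a K\"ahler surface, every real $(1,1)$-form $\psi$ satisfies $\psi\wedge\psi\leq(\mathrm{tr}_\omega\psi)^2\,d\mathrm{vol}$ pointwise. Applying Stokes' theorem, and then this inequality to each component, gives
\[
\int\langle\theta\wedge\theta\rangle=\int\langle\theta_k\wedge\theta_k\rangle\leq\norm{\mathrm{tr}_\omega\theta_k}_{L^2}^2\longrightarrow0.\qedhere
\]
\end{proof}

\section{A fixed point theorem with exceptions}\label{sec:fixed}
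In this section we prove Proposition \ref{prop:descent}. We fix $\lambda=10^{-9}$ and $\varepsilon=10^{-4}$, and $i,j,k$ always denotes a permutation of $1,2,3$.

\begin{definition}
A \emph{triangle} in a group $H=H_\emptyset$ consists of subgroups $H_i$ and $H_{ij}=H_{ji}\leq H_i\cap H_j$ such that the projections $E_I$ onto the vectors fixed by $H_I$ satisfy
\begin{align*}
\norm{E_{ij}E_{ik}-E_i}&\leq\lambda\quad\text{in every representation of }H_i,\\
\norm{E_{jk}E_i-E_\emptyset}&\leq\lambda\quad\text{in every representation of }H.
\end{align*}
\end{definition}

Fix a triangle and a finite index subgroup $\Lambda\leq H$. Give $\Omega=\Lambda\backslash H$ the uniform probability measure $\mu$. On $L^2(\Omega)$, the projection $E_I$ averages over $H_I$-orbits. For $x\in H$, put $\Lambda_I(x)=\Lambda\cap xH_Ix^{-1}$.

\begin{proposition}\label{prop:robust}
Let $\Lambda$ act isometrically on a Hadamard manifold $X$. Let $\mathcal{D}_i\subset\Omega$ be the set of cosets $\Lambda x$ for which $\Lambda_i(x)$ has no fixed point. If $\mu(\mathcal{D}_i)\leq\varepsilon$ for $i=1,2,3$, then $\Lambda$ has a fixed point.
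\end{proposition}

We first discard a small part of $\Omega$ containing the sets $\mathcal{D}_i$. We then minimize an energy over what remains, and finally return to the whole group.

\subsection{Discarding the exceptions}
\begin{lemma}\label{lm:prune}
Under the hypothesis of Proposition \ref{prop:robust}, there is a set $\Omega_0\subset\Omega$, disjoint from the $\mathcal{D}_i$ and with $\mu(\Omega_0)\geq1/2$, which contains at least $19/20$ of every $H_{jk}$-orbit that it meets.
\end{lemma}
\begin{proof}
Put $L=100$. We look for non-negative $H_I$-invariant functions $F_I$ on $\Omega$ satisfying
\begin{align*}
F_i&=\one_{\mathcal{D}_i}+L\,E_i(F_{ij}+F_{ik}),\\
F_{jk}&=L\big(|(E_{jk}-E_\emptyset)F_i|+|(E_{jk}-E_j)F_{ij}|+|(E_{jk}-E_k)F_{ik}|\big).
\end{align*}
Substituting the first equation into the second gives a self-map of the set of triples $(F_{12},F_{13},F_{23})$ of non-negative invariant functions. For the maximum of the $L^2$ norms, it has Lipschitz constant at most $L\lambda(2L+2)<1/2$. It therefore has a fixed point, and this satisfies $\norm{F_{jk}}\leq2L\lambda\sqrt\varepsilon\leq\sqrt\varepsilon$ and $\norm{F_i}\leq2\sqrt\varepsilon$.

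Let $\Omega_0$ be the set where all six functions are less than $1$. It avoids the $\mathcal{D}_i$, and its complement has measure at most $15\varepsilon$. Let $\omega\in\Omega_0$. The functions $F_j,F_k,F_{jk}$ are constant on the orbit $\omega H_{jk}$. The proportion of this orbit lying outside $\Omega_0$ is thus at most
\begin{align*}
E_{jk}(F_i+F_{ij}+F_{ik})(\omega)&\leq\frac{F_{jk}(\omega)}{L}+E_\emptyset F_i+E_jF_{ij}(\omega)+E_kF_{ik}(\omega)\\
&\leq\frac3L+2\sqrt\varepsilon=\frac1{20}.\qedhere
\end{align*}
\end{proof}

\subsection{Finite orbits}
Let $\Lambda$ act on a set $\mathcal{Y}$. An \emph{$i$-map} is a map $y$ from a union of double cosets $\Lambda xH_i$ to $\mathcal{Y}$, such that $y(\gamma xt)=\gamma y(x)$ for $\gamma\in\Lambda$ and $t\in H_i$.

\begin{lemma}\label{lm:glue}
If a $1$-map $y_1$ and a $2$-map $y_2$ are defined and equal over a subset of $\Omega$ of measure greater than $\lambda$, then $\Lambda$ has a finite orbit in $\mathcal{Y}$.
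\end{lemma}
\begin{proof}
Let $H$ act on $\Lambda\backslash(H\times\mathcal{Y})$ by right multiplication, and give every point of this set mass $1/|\Omega|$. The indicator function $f_i$ of the graph of $y_i$ is $H_i$-invariant and has $L^2$ norm at most one. By assumption $\langle f_1,f_2\rangle>\lambda$. On the other hand,
\[
\norm{E_1E_2-E_\emptyset}=\norm{E_1(E_{13}E_2-E_\emptyset)}\leq\lambda.
\]
Hence $E_\emptyset\neq0$, so $H$ has a finite orbit. The orbit of the class of $(x,y)$ is $\mathrm{Stab}_\Lambda(y)\backslash H$, so some $y$ has a stabilizer of finite index.
\end{proof}

\subsection{Proof of Proposition \ref{prop:robust}}
Put $\Omega_I=\Omega_0H_I$. Let $\mathcal{X}_i$ be the space of $i$-maps to $X$ defined over $\Omega_i$, with the $L^2$ metric. Since $\Omega_i$ avoids $\mathcal{D}_i$, this is a finite product of rescaled non-empty fixed sets of groups $\Lambda_i(x)$. It is therefore a complete Riemannian manifold. On $\mathcal{X}_1\times\mathcal{X}_2\times\mathcal{X}_3$ consider the smooth function
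\[
\En(p_1,p_2,p_3)=\sum_{j<k}\int_{\Omega_{jk}}\mathrm{dist}(p_j,p_k)^2\,d\mu.
\]

\begin{claim}
We have $|\nabla\En|^2\geq\En$.
\end{claim}
\begin{proof}
The $\Lambda$-equivariant vector fields along $p_i$ form a representation of $H_i$ under right translation. Its invariant vectors form the tangent space of $\mathcal{X}_i$ at $p_i$. Let $w_{ij}$ be the vector field equal to $\exp_{p_i}^{-1}(p_j)$ over $\Omega_{ij}$ and to zero elsewhere. It is $H_{ij}$-invariant, and the $i$-th component of the gradient is $\nabla_i\En=-2E_i(w_{ij}+w_{ik})$. Hence
\[
\langle w_{ij},w_{ik}\rangle\leq\langle E_iw_{ij},E_iw_{ik}\rangle+\lambda\norm{w_{ij}}\norm{w_{ik}}\leq\tfrac1{16}|\nabla_i\En|^2+\lambda\norm{w_{ij}}\norm{w_{ik}}.
\]
The pointwise norm $|w_{ij}|$ is constant on $H_{ij}$-orbits. By Lemma \ref{lm:prune} and the Cauchy--Schwarz inequality, the complement of $\Omega_0$ contributes at most $\frac1{20}\norm{w_{ij}}\norm{w_{ik}}$ in absolute value to the left-hand side. Since $\sum_i\norm{w_{ij}}\norm{w_{ik}}\leq\En$, we obtain
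\begin{equation}\label{eq:upper}
\int_{\Omega_0}\sum_i w_{ij}\cdot w_{ik}\,d\mu\leq\tfrac1{16}|\nabla\En|^2+\big(\lambda+\tfrac1{20}\big)\En.
\end{equation}
Over $\Omega_0$, non-positive curvature gives $\mathrm{dist}(p_j,p_k)^2\geq|w_{ij}-w_{ik}|^2$. Summing over $i$,
\[
\sum_iw_{ij}\cdot w_{ik}\geq\frac12\sum_{j<k}\mathrm{dist}(p_j,p_k)^2.
\]
By Lemma \ref{lm:prune}, the left-hand side of (\ref{eq:upper}) is thus at least $\frac{19}{40}\En$. The claim follows.
\end{proof}

Along the downward gradient flow of $\En$, the claim shows that $\En$ decays exponentially, and that the speed is at most $-2\frac{d}{dt}\sqrt{\En}$. A flow line therefore has finite length and converges to a zero of $\En$. There we have $p_1=p_2$ over $\Omega_0$. By Lemma \ref{lm:glue}, the group $\Lambda$ has a finite orbit in $X$, and hence a fixed point. \qed

\subsection{Proof of Proposition \ref{prop:descent}}
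For large $n$, extend $\ba=\ba_1$ to a $4N$-merge $\ba_1\ba_2\ba_3\ba_4$, where each $\ba_i$ is an $N$-merge. By Proposition \ref{prop:angles}, the groups $H_i=H_{\ba_i}$ and $H_{ij}=H_{\ba_i\ba_j}$, for $i,j\leq3$, form a triangle in $H$ once $n\geq n_0(h,N)$. The three groups $H_i$ are conjugate, so the sets $\mathcal{D}_i$ have equal measure. In setting (E), the result now follows from Proposition \ref{prop:robust}.

For setting (N), we apply Proposition \ref{prop:robust} twice. The collections $\ba_2,\ba_3,\ba_4$ define in the same way a triangle in $H_1$, whose three vertex groups are conjugate in $H_1$ to $H_{12}$. Using this triangle on each $H_1$-orbit in $\mathcal{D}_1$, we get the following statement.
\begin{itemize}
\item[$(\star)$] If $\Lambda$ acts without a fixed point on a Hadamard manifold $X'$, then so does $\Lambda_{12}(x)$, for a set of cosets $\Lambda x$ of measure at least $\varepsilon^2$.
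\end{itemize}

Suppose that $\Lambda$ is non-elementary on $X$, but that $\Lambda_1(x)$ is non-elementary only for a set of cosets of measure less than $\eta$. The same then holds for $\Lambda_2(x)$. Note that $\varepsilon^2-2\eta>\lambda$.

Apply $(\star)$ with $X'=X$. Over a set of measure greater than $\lambda$, the groups $\Lambda_1(x)$ and $\Lambda_2(x)$ are elementary and have a common unbounded subgroup. By Lemma \ref{lm:small}(3), they have the same non-empty finite limit set. Lemma \ref{lm:glue}, applied to these limit sets, shows that a finite index subgroup of $\Lambda$ fixes a point of $\partial X$. Replace $\Lambda$ by this subgroup, which does not change any of the proportions.

As $\Lambda$ is non-elementary, its Busemann homomorphism $\chi$ is non-zero. Apply $(\star)$ to the action on $X'=\mathbb{R}$ by the translations $\chi$. Over a set of measure greater than $\lambda$, the groups $\Lambda_1(x)$ and $\Lambda_2(x)$ are elementary on $X$ and share a loxodromic element, so they have the same limit set of two points. By Lemma \ref{lm:glue}, the group $\Lambda$ has a finite orbit on the two-element subsets of $\partial X$. It is then elementary, a contradiction. \qed

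\section{Representations in infinite genus}\label{sec:infinite}
Let $\Sigma_\infty$ be the one-ended oriented surface of infinite genus. It is an increasing union of surfaces $\Sigma_k^1$ of type $(k,1)$, and we put $G_\infty=\Mod(\Sigma_\infty)=\bigcup_k\Mod(\Sigma_k^1)$. Fix a representation $V$ of $G_\infty$. For a subsurface $Y\subset\Sigma_\infty$, not necessarily compact, let $E_Y$ be the projection onto the vectors fixed by $\Mod(Y)$, and let $Y^c$ be the closure of the complement of $Y$.

Let $C\subset\Sigma_\infty$ be plain of type $(h,b)$, with $b\geq2$. For $m\geq1$, let $S_m\supset C$ be a plain subsurface of type $(h,mb)$ obtained by attaching to each hole of $C$ a disk with $m$ holes.

\begin{proposition}\label{prop:exponential}
Let $w\in V$ be fixed by $\Mod(C^c)$ and orthogonal to the $G_\infty$-invariant vectors. Let $f\in V$ be fixed by every element of $G_\infty$ that preserves $S_m$. Then
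\[
|\langle w,f\rangle|\leq(2h+b-1)\,2^{(1-m)/2}\,\norm{w}\norm{f}.
\]
\end{proposition}

\subsection{Attaching a band}
We use the following standard fact.

\begin{lemma}\label{lm:band}
Let $Y$ be a compact connected surface of genus at least two, and let $Y'$ be an oriented surface obtained by attaching a band to $Y$. Let $e$ be a curve that runs once over the band and meets $Y$ in a non-separating arc. Then $\Mod(Y')$ is generated by $\Mod(Y)$ and the Dehn twist $T_e$.
\end{lemma}
\begin{proof}
The group $\Mod(Y')$ is generated by the twists about a Humphries system of curves \cite[\S4.4.4]{FM}, \cite{LP}. The cocore of the band is a non-separating arc in $Y'$, and such arcs have at most two topological types. If the cocore joins different holes, we can place the system so that the cocore is dual to one of the parallel curves separating the holes. Otherwise we can make it dual to the last curve of the chain. In either case exactly one curve $e'$ of the system meets the cocore, and it does so once. The arc $e'\cap Y$ crosses another curve of the system once, so it is non-separating. Hence some element of $\Mod(Y)$ takes $e$ to $e'$.
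\end{proof}

\subsection{A de Finetti lemma}
Let $R\subset\Sigma_\infty$ be a connected subsurface with $R^c$ compact and non-empty. Let $\beta\subset R^c$ be a band attached to $R$ along two intervals $I,I'\subset\partial R$.

\begin{lemma}\label{lm:definetti}
Let $R'\subset R$ be a connected subsurface that contains a neighbourhood of the end and satisfies $R'\cap\partial R=I\cup I'$. If $w$ is fixed by $\Mod(R)$, then $E_{R'\cup\beta}\,w=E_{R\cup\beta}\,w$.
\end{lemma}
\begin{proof}
Call a compact connected subsurface $Y\subset R$ a \emph{probe} if it has one boundary circle, $Y\cap\partial R=I\cup I'$, and $R\setminus Y$ is connected. By the classification of surfaces, $\Mod(R)$ is transitive on probes of a given genus $k$. As $w$ is fixed by $\Mod(R)$, the number
\[
\nu_k=\norm{E_{Y\cup\beta}\,w}
\]
depends only on $k$. It decreases to a limit $\nu$ as $k\to\infty$.

The surface $R'$ contains probes of every genus. Indeed, we can join $I$ to $I'$ in $R'$ by a strip that runs over a distant handle, and so does not separate $R$. We then connect this strip by a thin band to a distant subsurface of type $(k,1)$. It follows that $\norm{E_{R'\cup\beta}\,w}\leq\nu$. Since the two projections in the statement are nested, it suffices to show that $\norm{E_{R\cup\beta}\,w}=\nu$.

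Put $J=\partial R\setminus(I\cup I')$. Choose disjoint arcs $\tau_1,\dots,\tau_q$ in $R$ with endpoints in $J$, such that $J\cup\tau_1\cup\dots\cup\tau_q$ is connected, and such that cutting along them leaves a connected surface with one boundary circle. To do this, repeatedly cut along arcs joining different boundary circles. If $I$ and $I'$ lie on the same circle, begin with a non-separating arc joining the two segments of that circle between them.

Exhaust $R$ by compact connected surfaces $K_1\subset K_2\subset\cdots$ of large genus, each containing $\partial R$ and the $\tau_i$ and having exactly one further boundary circle. Choose a proper ray $\tau_0$ starting in $J$, disjoint from the other $\tau_i$, that crosses each of these further circles once. Cutting $K_l$ along $\tau_0,\dots,\tau_q$ gives an increasing sequence of probes $Y_l$, whose genus tends to infinity. Let
\[
w_\infty=\lim_{l\to\infty}E_{Y_l\cup\beta}\,w.
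\]
This vector has norm $\nu$ and is fixed by every $\Mod(Y_l\cup\beta)$. If a probe $Y$ of genus $k$ is contained in some $Y_l$, then
\begin{equation}\label{eq:nested}
\norm{E_{Y\cup\beta}\,w-w_\infty}^2=\nu_k^2-\nu^2.
\end{equation}

For $0\leq i\leq q$, choose a curve $e_i$ in the interior of $K_1$ that crosses $\tau_i$ once, misses the other $\tau_j$, and meets $Y_1$ in a non-separating arc. Cut $Y_l$ along this arc, and then along an arc that joins the two resulting boundary circles and avoids $I\cup I'$. We get a probe $Y\subset Y_l$ that is disjoint from $e_i$, and whose genus is one less than that of $Y_l$. The twist $T_{e_i}$ fixes $w$ and commutes with $\Mod(Y\cup\beta)$, so it fixes $E_{Y\cup\beta}\,w$. Letting $l\to\infty$ in (\ref{eq:nested}), we see that $T_{e_i}$ fixes $w_\infty$.

By Lemma \ref{lm:band}, applied once for each $\tau_i$, the group $\Mod(K_l)$ is generated by $\Mod(Y_l)$ and the $T_{e_i}$. By one more application, $\Mod(K_l\cup\beta)$ is generated by $\Mod(K_l)$ and a twist supported in $Y_l\cup\beta$. Thus $w_\infty$ is fixed by $\Mod(R\cup\beta)$. Since $w_\infty$ is the projection of $w$ onto a space containing all such vectors, we conclude that $w_\infty=E_{R\cup\beta}\,w$.
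\end{proof}

\subsection{Proof of Proposition \ref{prop:exponential}}
Put $s=2h+b-1$. Choose disjoint bands $\beta_1,\dots,\beta_s\subset C$, each joining two different holes, whose removal leaves a disk. For example, take $2h+1$ bands between the first two holes, as in the gluing of opposite sides of a $(4h+2)$-gon, and one band from the first hole to each remaining hole. Put $R_j=C^c\cup\beta_1\cup\dots\cup\beta_j$. Then $E_{R_0}w=w$. Also $E_{R_s}w=0$, because $R_s$ is the complement of a disk, so that $\Mod(R_s)$ surjects onto $G_\infty$. Therefore
\[
w=\sum_{j=1}^sw_j,\qquad w_j=E_{R_{j-1}}w-E_{R_j}w,
\]
and $\norm{w_j}\leq\norm{w}$. It suffices to show that $|\langle w_j,f\rangle|\leq2^{(1-m)/2}\norm{w_j}\norm{f}$ for each $j$.

Put $U=S_m^c$. The band $\beta_j$ joins two of the holed disks that make up $S_m\setminus C$. Their union with $\beta_j$ is a disk $D$ with $2m$ holes. Draw $D$ as a rectangle in which $\beta_j$ is a vertical strip, with a column of $m$ holes on each side. For a straight segment $\delta$ joining two of these holes, let $U_\delta$ be the union of $U$ and a thin neighbourhood of $\delta$.

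If $\delta$ joins adjacent holes of one column, then $U_\delta\subset R_0$, and so $E_{U_\delta}w_j=w_j$. If $\delta$ joins the two columns, then $U_\delta$ is isotopic to $R'\cup\beta_j$, where $R'$ is the union of $U$ and two strips leading to the ends of $\beta_j$. Lemma \ref{lm:definetti}, with $R=R_{j-1}$, gives $E_{U_\delta}w_j=E_{R_j}w_j=0$. In summary,
\begin{equation}\label{eq:zero-one}
E_{U_\delta}w_j=\begin{cases}w_j&\text{if }\delta\text{ stays in one column},\\0&\text{if }\delta\text{ joins the two columns}.\end{cases}
\end{equation}

Let $\sigma=\sigma_1\cdots\sigma_{2m}$ be a word with $m$ letters ``left'' and $m$ letters ``right'' that begins with ``left''. There are $\binom{2m-1}{m}\geq2^{m-1}$ such words. Each determines an embedded chain of $2m-1$ straight segments, which visits the holes of each column from top to bottom, passing between the columns as $\sigma$ prescribes. Fix one such chain $\delta_1,\dots,\delta_{2m-1}$. For each $\sigma$, there is a homeomorphism of $D$ that fixes the outer boundary, permutes the holes, and takes the chain of $\sigma$ to the fixed chain. Since $U$ is connected, it extends to an element $t_\sigma\in G_\infty$ preserving $S_m$.

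By (\ref{eq:zero-one}), the projection $E_{U_{\delta_i}}$ fixes $t_\sigma w_j$ if $\sigma_i=\sigma_{i+1}$, and annihilates it otherwise. A word is determined by its first letter and by the positions at which the letter changes. Hence the vectors $t_\sigma w_j$ are pairwise orthogonal. As $f$ is fixed by every $t_\sigma$, they all have inner product $\langle w_j,f\rangle$ with $f$. Bessel's inequality gives $2^{m-1}\langle w_j,f\rangle^2\leq\norm{w_j}^2\norm{f}^2$, as required. \qed

\section{Proof of Proposition \ref{prop:spread}}\label{sec:spread}
Fix $h$ and $b\geq n_0(h,1)$. Give $\Gamma\backslash G$ the uniform probability measure $\mu$, and put
\[
\mathcal{A}(S)=\{\Gamma x\in\Gamma\backslash G: xS\text{ is active}\}.
\]
This set increases with $S$. For the representation of $G$ on $L^2(\Gamma\backslash G)$ by right translation, we have $t\cdot\one_{\mathcal{A}(S)}=\one_{\mathcal{A}(tS)}$. For $S$ plain of type $(h,n)$, the measure $a(n)=\mu(\mathcal{A}(S))$ therefore does not depend on $S$.

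\subsection{Subexponential growth}
\begin{lemma}\label{lm:growth}
There is a constant $K$, depending only on $h$ and $b$, such that $a(mb)\leq K(3/2)^m\,a(b)$ whenever $g\geq h+mb$.
\end{lemma}
\begin{proof}
We first show that for $n_0(h,N)\leq n\leq g-h$,
\begin{equation}\label{eq:step}
a(n)\leq\frac{2N+1}{\eta}\,a(n-N).
\end{equation}
Let $S$ be plain of type $(h,n)$, divide its holes as evenly as possible into $A$ and $B$, and let $\ba$ be an $N$-merge. Let $y_1,\dots,y_q$ represent the cosets in $\Mod(S)\backslash H$. Let $G_l\leq G$ be the image of $\Mod(S)\cap H_{y_l\ba}$, and let $\mathcal{B}_l$ be the set of cosets $\Gamma x$ for which $\Gamma\cap xG_lx^{-1}$ is not small.

Consider a $G(S)$-orbit $\mathcal{O}=\Gamma xG(S)$ in $\mathcal{A}(S)$. It is identified with $\Lambda\backslash\Mod(S)$, where $\Lambda$ is the preimage of $x^{-1}\Gamma x$. The group $\Lambda$ acts on $X$ through conjugation by $x$, and it is not small. Proposition \ref{prop:descent} says that $\frac1q\sum_l\mu(\mathcal{B}_l\cap\mathcal{O})\geq\eta\,\mu(\mathcal{O})$. Summing over the orbits gives
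\[
\eta\,a(n)\leq\frac1q\sum_l\mu(\mathcal{B}_l).
\]
By (\ref{eq:product}), the set $\mathcal{B}_l$ is covered by $\mathcal{A}(S_{y_l\ba})$ and by the sets $\mathcal{A}$ of $2N$ non-separating annuli. The subsurface $S_{y_l\ba}$ is plain of type $(h,n-N)$, and every non-separating annulus lies in a plain subsurface of this type. Thus $\mu(\mathcal{B}_l)\leq(2N+1)\,a(n-N)$, which proves (\ref{eq:step}).

Choose $N$ so large that $((2N+1)/\eta)^{b/N}\leq3/2$. Starting from $n=mb$, apply (\ref{eq:step}) with this $N$ as long as $n\geq n_0(h,N)+b$. This takes at most $mb/N$ steps. A bounded number of applications with $N=1$ then reaches $n=b$.
\end{proof}

\subsection{Passing to infinite genus}
Suppose that Proposition \ref{prop:spread} fails. Then there is a sequence of actions of finite index subgroups $\Gamma_j\leq\Mod_{g_j}$ such that $a_j(b)>0$, while the maximal number $r_j$ of disjoint active plain subsurfaces of type $(h,b)$ satisfies $r_j/g_j\to0$. Since $r_j\geq1$, we have $g_j\to\infty$.

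Let $V_j=L^2(\Gamma_j\backslash\Mod_{g_j})$, for the rescaled measure $\mu/a_j(b)$. Let $V$ be the Hilbert space ultraproduct of the $V_j$ along a non-principal ultrafilter. Embed $\Sigma^1_{g_j-1}$ in $\Sigma_{g_j}$. Each element of $G_\infty$ then acts on $V_j$ for all large $j$, so $V$ is a representation of $G_\infty$.

Let $C\subset S_m\subset\Sigma_\infty$ be as in \S\ref{sec:infinite}. For large $j$, these are plain subsurfaces of $\Sigma_{g_j}$. By Lemma \ref{lm:growth}, the functions $\one_{\mathcal{A}_j(C)}$ and $\one_{\mathcal{A}_j(S_m)}$ have bounded norms in $V_j$ for each fixed $m$. They define vectors $w$ and $f_m$ in $V$. As $\mathcal{A}_j(C)\subset\mathcal{A}_j(S_m)$, we have
\begin{equation}\label{eq:vectors}
\norm{w}=1,\qquad\langle w,f_m\rangle=1,\qquad\norm{f_m}^2\leq K(3/2)^m.
\end{equation}
The vector $w$ is fixed by $\Mod(C^c)$, and $f_m$ is fixed by the stabilizer of $S_m$.

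\begin{claim}
The vector $w$ is orthogonal to the $G_\infty$-invariant vectors.
\end{claim}
\begin{proof}
Choose $k$ with $C\subset\Sigma_k^1$. There are $q_j=\lfloor g_j/k\rfloor$ disjoint orientation-preserving embeddings of $\Sigma_k^1$ in $\Sigma_{g_j}$, and they give disjoint plain copies $C_1,\dots,C_{q_j}$ of $C$. All ordered pairs of disjoint embeddings are equivalent under $\Mod_{g_j}$. Hence the unit vectors $\one_{\mathcal{A}_j(C_i)}\in V_j$ have a common pairwise inner product $\rho_j\geq0$. Their sum $F$ is pointwise at most $r_j$, so
\[
q_j(q_j-1)\rho_j\leq\int F^2\leq r_j\int F=r_jq_j.
\]
Thus $\rho_j\to0$. Choose $t_1,t_2,\ldots\in G_\infty$ such that the surfaces $t_i\Sigma_k^1$ are pairwise disjoint. The vectors $t_iw$ are then orthonormal. An invariant vector has the same inner product with all of them, so this inner product is zero.
\end{proof}

\subsection{Finishing the proof}
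Proposition \ref{prop:exponential} now applies to $w$ and $f_m$. Together with (\ref{eq:vectors}), it gives
\[
1\leq(2h+b-1)^2\,2^{1-m}\,K\,(3/2)^m
\]
for every $m$. This is false for large $m$, and Proposition \ref{prop:spread} follows. The proofs of Theorems \ref{thm:negative} and \ref{thm:nonpositive} are now complete. \qed

\section{Applications}\label{sec:applications}

\subsection{Proof of Corollary \ref{cor:manifolds}}
After rescaling, the universal cover of $M$ has curvature at most $-1$. The group $\pi_1(M)$ acts on it freely, properly and without parabolic elements, so its elementary subgroups are cyclic. Part (1) therefore follows from Theorem \ref{thm:negative}.

For (2), suppose that the point-pushing elements of the subgroup have cyclic image. This image is normal in the image of the whole subgroup. If it is non-trivial, the whole image preserves its axis, and is cyclic. If it is trivial, the homomorphism factors through a finite index subgroup of $\Mod_g$ by the Birman exact sequence, and (1) applies.

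For (3), apply Theorem \ref{thm:negative} to the rank one symmetric space. The image fixes a point, fixes a boundary point, or preserves a geodesic. The corresponding stabilizers are closed amenable subgroups. \qed

\subsection{Proof of Corollary \ref{cor:hyperbolic}}
Let $\phi$ be a surjection from $\Mod_g$ onto a Gromov hyperbolic group that acts on a Hadamard manifold without a fixed point. For large $g$, Theorem \ref{thm:nonpositive} gives disjoint copies $S_1,S_2$ of $S_*$ such that the commuting groups $\phi(G(S_1))$ and $\phi(G(S_2))$ are both infinite. In a hyperbolic group, every infinite subgroup contains an element of infinite order, and the centralizer of such an element is virtually cyclic. Hence $\phi(G(S_1))$ is infinite and virtually cyclic, so it surjects onto $\mathbb{Z}$ or onto the infinite dihedral group. This is impossible, because $S_*$ has genus at least three and $\Mod(S_*)$ is therefore perfect \cite[\S5.1]{FM}. \qed

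\end{document}
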